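\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tQ}{\widetilde{\mathcal Q}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fs}{\mathfrak s}
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
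\newtheorem{Remark}[Theorem]{Remark}

\title{Higher genus meanders with exactly $N$ crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A meander of genus $g$ is a pair of transverse simple closed curves on a closed oriented surface of genus $g$. When the number $n$ of bigons is fixed, the number of meanders with \textit{at most} $N$ crossings is known to grow polynomially.

We find the number of meanders with \textit{exactly} $N$ crossings, with a power saving error term, for all $g$ and $n$ with $2g+n\ge4$. The main term is the product of $N^{6g-7+2n}$, an Euler product over the odd primes dividing $N$, and an explicit rational number depending on $N$ modulo $4$ (modulo $8$ in one case). We also count oriented meanders, and find the probability that an arc system with exactly $N$ arcs closes up into a meander.

The proofs apply the circle method in period coordinates. They rely on a spectral gap for the $\SL_2(\R)$-action which is uniform over all congruence covers of a stratum of Abelian or quadratic differentials.
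\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classical meanders}
A closed \textit{meander} is a simple closed curve in the plane which crosses a fixed oriented line transversally, taken up to isotopy. The asymptotic number of meanders with $N$ crossings is unknown; see~\cite{LZ} for exponential bounds. Adding a point at infinity turns a meander into a pair of simple closed curves on the sphere. V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich showed in~\cite{DGZZ1} that the problem becomes tractable once the number of bigons formed by this pair is fixed. The number of meanders with at most $N$ crossings is then asymptotic to an explicit constant times a power of $N$.

Such a statement averages over the number of crossings. The individual terms behave less regularly. For example, we prove that the number of plane meanders with exactly $2k$ crossings which form five bigons on the sphere is
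\begin{equation}\label{eq:five}
\frac{5-(-1)^k}{18}\,k^4\prod_{p\mid k,\ p>2}\Big(1-\frac1{p^3}\Big)+O(k^{4-\kappa})
\end{equation}
for some $\kappa>0$. Products over $p$ always run over primes.

\subsection{Higher genus meanders}
The main theorem of~\cite{DGZZ3} extends the cumulative count to all genera. There are $C_{g,n}N^d+o(N^d)$ meanders of genus $g$ with $n$ bigons and at most $2N$ crossings, where $d=6g-6+2n$. F.~Arana-Herrera~\cite{AH}, building on work of A.~Eskin, M.~Mirzakhani and A.~Mohammadi~\cite{EMM}, obtained an error term $O(N^{d-\kappa})$ in the underlying count of square-tiled surfaces. To our knowledge this is the strongest earlier result. It controls the number of crossings only in windows longer than $N^{1-\kappa}$.

We remove the averaging altogether and keep a power saving. Theorem~\ref{th:main} counts the meanders with exactly $N$ crossings, up to $O(N^{d-1-\kappa})$, in the whole range $2g+n\ge4$ of~\cite{DGZZ3}. Summation over $N$ gives back the cumulative count with a power saving. Theorem~\ref{th:oriented} does the same for oriented meanders.

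Our exponent $\kappa$ is not explicit, and nothing is claimed uniformly in $g$ and $n$. In particular, the results do not bear on the total number of classical meanders.

\subsection{Technique of the proofs}
A meander with $N$ crossings defines a square-tiled surface. Its period coordinates are two integer vectors $u,w$ with $\omega(u,w)=N$, where $\omega$ is an intersection form. As in~\cite{DGZZ1}, connectedness of one curve is locally a condition on $u$ alone, and connectedness of the other is a condition on $w$ alone. So we have to evaluate a bilinear sum $\sum a(u)b(w)$ over a quadric, and we do this by the circle method.

On the minor arcs it suffices to know that $a$ and $b$ are bounded. Bilinear structure is used in a similar way in the orbit problems of J.~Bourgain and A.~Kontorovich~\cite{BK}. To reach forms of rank four we use the delta symbol of W.~Duke, J.~Friedlander and H.~Iwaniec~\cite{DFI}.

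On the major arcs we need the distribution of simple closed curves modulo $q$, for $q$ up to a power of $N$. This calls for a spectral gap which is uniform in $q$. M.~Magee~\cite{Magee} proved such a gap for strata of Abelian differentials and levels coprime to a fixed integer; see also~\cite{MR}. We need quadratic differentials and all levels. We obtain them by a different method from the gap on the stratum itself, which is due to A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz~\cite{AGY} and to A.~Avila and M.~J.~Resende~\cite{AR}.

\subsection{Structure of the paper}
Section~\ref{s:results} states the results. Section~\ref{s:periods} collects facts on period coordinates, and Section~\ref{s:monodromy} describes the monodromy group. Section~\ref{s:equi} proves equidistribution in residue classes, which is used for the count in Section~\ref{s:count}. Section~\ref{s:proofs} computes the factor at the prime $2$ and finishes the proofs. Appendix~\ref{a:gap}, on the spectral gap, makes no reference to meanders and may be useful elsewhere. Appendix~\ref{a:sums} contains two lemmas on exponential sums.

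\section{Meanders and arc systems with exactly $N$ crossings}\label{s:results}

\subsection{Count of higher genus meanders}
We use the definitions of~\cite{DGZZ3}. A \textit{meander of genus $g$} is an ordered pair of intersecting transverse simple closed curves on a closed oriented surface of genus $g$, up to orientation preserving diffeomorphisms. A \textit{bigon} is a boundary circle of a regular neighborhood of their union which runs along two edges. A meander is \textit{oriented} if the curves carry orientations for which all crossings are positive.

We count a meander with weight $1/|\Aut|$, where $\Aut$ is its symmetry group acting on the half-edges of the union of the curves. The constants of~\cite{DGZZ3} are obtained by dividing by the number of labelings, so they correspond to these weights. The weights can be dropped if $2g+n\ge5$, and for oriented meanders; see Remark~\ref{r:weights}.

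Let $m_{g,n}(N)$ be the number of meanders of genus $g$ with $n$ bigons and exactly $N$ crossings. Let $m_g^+(N)$ be the number of oriented meanders of genus $g$ with exactly $N$ crossings. By~\cite[Theorems 2.5 and 2.7]{DGZZ3},
\[
\sum_{k\le 2N}m_{g,n}(k)\sim C_{g,n}N^{6g-6+2n},\qquad
\sum_{k\le N}m^+_g(k)\sim C_g^+N^{4g-3},
\]
where the constants are explicit rational multiples of $\pi^{-(6g-6+2n)}$ and of $\pi^{-2g}$ respectively.

We now define the arithmetic factors. The odd primes contribute
\[
\fs_r(N)=(1-2^{-r})\,\zeta(r)\prod_{p\mid N,\ p>2}(1-p^{1-r}).
\]
The prime $2$ sees the topological types of the curves. Put $h=3g-4+n$. Let $\pi_0$ and $\pi(g_1,n_1)$, for $0\le g_1\le g$ and $0\le n_1\le n$, be the numbers with total sum $1$ which are proportional to
\begin{equation}\label{eq:weights}
\sum_{k=0}^{h}\binom hk\langle\tau_0^n\tau_k\tau_{h-k}\rangle_{g-1}
\qquad\text{and}\qquad
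\frac1{24^g\,g_1!\,(g-g_1)!}\binom n{n_1}\binom h{3g_1-2+n_1}
\end{equation}
respectively. The brackets are Witten--Kontsevich correlators, and $\pi_0=0$ if $g=0$. By~\cite[Lemma 6.3]{DGZZ3}, $\pi_0$ is the asymptotic proportion of single-band square-tiled surfaces whose core curve is non-separating. Likewise $\pi(g_1,n_1)$ is the proportion for which the core separates and a randomly chosen side has genus $g_1$ and $n_1$ poles.

Let $K_m(k,l)=\binom ml^{-1}\sum_j(-1)^j\binom kj\binom{m-k}{l-j}$. This is the mean of $(-1)^{|A\cap A'|}$ over subsets $A,A'$ of sizes $k,l$ in a set of size $m$. For $(g,n)\ne(2,0)$ put
\[
B_{g,n}=\sum\pi(g_1,n_1)\,\pi(g_2,n_2)\,K_{4g-4+n}(4g_1-2+n_1,\,4g_2-2+n_2)\,K_n(n_1,n_2),
\]
where $(g_1,n_1)$ and $(g_2,n_2)$ run independently over the types of nonzero weight. Put $B_{2,0}=-13/1715$. Finally, let $s=\pi_0^2/(1-4^{-g})$ for $g\ge1$, let $s=0$ for $g=0$, and define
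\begin{equation}\label{eq:sigma}
\sigma_{g,n}(N)=\begin{cases}s&\text{for odd }N,\\ 2-s+2(-1)^{N/2}B_{g,n}&\text{for even }N,\end{cases}
\end{equation}
except that for $(g,n)=(1,2)$ and $4\mid N$ we add $-\frac2{625}(-1)^{N/4}$.

\begin{Theorem}\label{th:main}
Let $2g+n\ge4$ and $d=6g-6+2n$. There is $\kappa=\kappa(g,n)>0$ such that
\[
m_{g,n}(N)=\frac{d\,C_{g,n}}{2^d}\,\sigma_{g,n}(N)\,\fs_d(N)\,N^{d-1}+O(N^{d-1-\kappa}).
\]
The factor $\sigma_{g,n}(N)$ is positive, unless $g=0$ and $N$ is odd.
\end{Theorem}

\begin{Theorem}\label{th:oriented}
For every $g\ge2$ there is $\kappa=\kappa(g)>0$ such that
\[
m_g^+(N)=(4g-3)\,\zeta(2g)\,C_g^+\,N^{4g-4}\prod_{p\mid N}(1-p^{1-2g})+O(N^{4g-4-\kappa}).
\]
\end{Theorem}

Both theorems are proved in Section~\ref{s:proofs}. The powers of $\pi$ in $C_{g,n}$ and $C_g^+$ cancel against the zeta values, so the leading constants are rational.

\begin{Example}
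There are $4k\,m_{0,n}(2k)$ plane meanders with $2k$ crossings and $n$ bigons on the sphere: one chooses the edge of the first curve containing infinity and an orientation of that curve. The values $C_{0,5}=5/(3\pi^4)$ and $B_{0,5}=-1/5$ give~\eqref{eq:five}. The value $C_2^+=3/(16\pi^4)$ gives
\[
m_2^+(N)=\frac{N^4}{96}\prod_{p\mid N}(1-p^{-3})+O(N^{4-\kappa}).
\]
\end{Example}

\subsection{Probability of getting a meander from an arc system}
Following~\cite{DGZZ3}, take a system of $N$ disjoint arcs on a surface with two boundary circles, with $N$ endpoints on each circle. Glue the circles so that the endpoints match. Among such couples (arc system; gluing) of resulting genus $g$ with $n$ bigons, let $P^{=}_{g,n}(N)$ be the weighted proportion of meanders. Define $P^{=,+}_g(N)$ in the same way for oriented arc systems. Let $P_{g,n}$ and $P_g^+$ be the limits, found in~\cite{DGZZ3}, of the corresponding proportions for at most $N$ arcs.

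\begin{Corollary}\label{c:arcs}
In the ranges of Theorems~\ref{th:main} and~\ref{th:oriented}, and with $N$ even if $g=0$,
\[
P^=_{g,n}(N)=\frac{P_{g,n}\,\sigma_{g,n}(N)\,\fs_d(N)}{\pi_0+2(1-\pi_0)\one_{2\mid N}}+O(N^{-\kappa}),
\qquad
P^{=,+}_g(N)=P_g^+\zeta(2g)\prod_{p\mid N}(1-p^{1-2g})+O(N^{-\kappa}).
\]
\end{Corollary}

In particular, neither probability has a limit as $N\to\infty$.

\subsection{Meanders of special combinatorial types}
Prescribing the numbers of all non-quadrangular faces of a filling meander amounts to choosing a stratum. Let $\cQ$ be a connected component of a stratum of Abelian differentials, or of quadratic differentials which are not global squares. Singularities are unlabeled, and there are no marked regular points. Let $d=\dim_{\mathbb C}\cQ$. Put $r=2g$ in the Abelian case. In the quadratic case let $r$ be $2g-2$ plus the number of singularities of odd order.

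\begin{Theorem}\label{th:strata}
Suppose that $r\ge4$. The weighted number of square-tiled surfaces in $\cQ$ with exactly $N$ squares, forming a single horizontal band and a single vertical band, is
\[
d\,c_{\cQ}\,\sigma_{\cQ}(N)\,\fs_r(N)\,N^{d-1}+O(N^{d-1-\kappa}).
\]
Here $\kappa>0$, the count with at most $N$ squares is asymptotic to $c_{\cQ}N^d$, and $\sigma_{\cQ}$ is a periodic function of mean $1$ whose period is a power of $2$.
\end{Theorem}

Theorem~\ref{th:strata} is proved in Section~\ref{s:count}. Apart from the torus, the condition $r\ge4$ excludes only $\cQ(-1^4)$, $\cQ(2,-1^2)$ and $\cQ(2,2)$. The first of these is elementary, and we do not treat the other two.

\section{Square-tiled surfaces and period coordinates}\label{s:periods}

Fix $\cQ$ with $r\ge4$. Large constants $C$ and small constants $c,\kappa>0$ depend only on $\cQ$ and may change from line to line. We write $e(t)=e^{2\pi it}$.

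\subsection{Period coordinates}
Let $S$ be a surface in $\cQ$ with singular set $\Sigma$. Let $\Lambda\cong\Z^d$ be the first homology of $S\setminus\Sigma$ with coefficients in $\Z$ twisted by the sign of the linear holonomy. By duality, its elements are the additive integer functions on the locally oriented edges of a triangulation with vertex set $\Sigma$. A closed curve with trivial holonomy has a class in $\Lambda$, defined up to sign.

Let $\omega$ be the intersection form, $\bar\Lambda=\Lambda/\ker\omega$ and $E=\Lambda\otimes\R$. The rank of $\bar\Lambda$ is $r$, and $\omega$ is unimodular on $\bar\Lambda\otimes\Z[1/2]$. Indeed, in the quadratic case this module is the anti-invariant homology of the closed orientation cover, and $\omega$ is half of its intersection form.

Let $\tQ$ be the connected cover of $\cQ$ which trivializes the monodromy on $\Lambda$, and let $\Gamma\subset\Aut(\Lambda,\omega)$ be its deck group. Real and imaginary periods give a local diffeomorphism $x\mapsto(u,w)$ from $\tQ$ to $E\times E$, with $\Area(x)=\omega(u,w)$. Square-tiled surfaces, tiled by unit squares, are the points with $u,w\in\Lambda$. The group $\SL_2(\R)$ acts on $\tQ$ and commutes with $\Gamma$. We put
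\[
g_t(u,w)=(e^tu,e^{-t}w),\qquad h_t(u,w)=(u+tw,w).
\]

Let $\lambda=du\,dw$, normalized by $\Lambda$. Let $M\subset\tQ$ be the unit area locus, with the measure $\mu$ defined by $d\lambda=A^{d-1}dA\,d\mu$, where $A$ is the area. Integrals of $\Gamma$-invariant functions are taken over the quotient, where a point has weight $1/|\operatorname{Stab}_\Gamma|$. This weight differs from $1/|\Aut|$ by a constant factor, which affects both sides of our formulas equally. Put $v=\lambda\{\Area\le1\}$. Then $\mu(\Gamma\backslash M)=dv$, and there are asymptotically $vN^d$ square-tiled surfaces with at most $N$ squares.

A \textit{triangulation chart} is a connected component of the set of periods for which the triangles of a given triangulation are nondegenerate and positively oriented. There are finitely many of them, and we fix a lift of each to $\tQ$. In such a chart the horizontal measured foliation depends only on $w$, and the vertical one only on $u$.

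Besides a fixed Euclidean norm on $E\times E$ we use the $\Gamma$-invariant norm $\|y\|_x=\sup_e|y(e)|/|x(e)|$ of~\cite{AGY}. The supremum is over the saddle connections $e$ of $x$. It satisfies $\|gy\|_{gx}\le\|g\|^2\|y\|_x$ for $g\in\SL_2(\R)$. Let $\sys(x)$ be the length of the shortest saddle connection.

\begin{Lemma}\label{l:boxes}
For $0<\eps<1/2$ there are at most $\eps^{-C}$ boxes $U_j=B_j\times B_j'$ in the triangulation charts, each a product of two balls of radius at least $\eps^C$, with the following properties.
\begin{enumerate}
\item[(a)] On $U_j$ the periods are bounded by $\eps^{-C}$, the area varies by at most $1/4$, and the two norms agree up to a factor $\eps^{-C}$.
\item[(b)] For all $i,j$, at most $\eps^{-C}$ elements $\gamma\in\Gamma$ satisfy $\gamma U_i\cap U_j\ne\emptyset$.
\item[(c)] There are $\psi_j\in C_c^\infty(U_j)$ with $\psi_j\ge0$ and $\|\psi_j\|_{C^{2d+2}}\le\eps^{-C}$ such that $\Psi_\eps=\sum_{j,\gamma}\psi_j\circ\gamma$ is at most $1$, and equals $1$ on the set $\{1/2\le\Area\le2,\ \sys\ge\eps\}$.
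\end{enumerate}
\end{Lemma}

\begin{proof}
For a surface in the last set, the Delaunay triangles have sides of length at least $\eps$ and circumradius at most $C/\eps$, see~\cite[\S\S4--5]{MS}. Their areas are therefore at least $c\eps^4$. Modulo $\Gamma$ the surface thus lies in a triangulation chart, at distance at least $\eps^C$ from its boundary. Cover these points by much smaller boxes, so that the concentric boxes of half the size still cover them.

To compare the norms in one direction, evaluate $y$ on the edges. In the other direction, integrate the piecewise constant form defined by $y$ along a saddle connection. This gives (a). An element $\gamma$ as in (b) preserves the norms $\|\cdot\|_x$, so it is an integer matrix with entries at most $\eps^{-C}$. This gives (b).

Take bump functions $\theta_j$ on $U_j$ equal to $1$ on the half-size boxes, and put $\Theta=\sum_{j,\gamma}\theta_j\circ\gamma$. Let $\psi_j=\theta_j\,\chi(\Theta)$, where $\chi\ge0$ is smooth, $t\chi(t)\le1$, and $\chi(t)=1/t$ for $t\ge1$.
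\end{proof}

\subsection{Single-band surfaces}
A surface is \textit{single-band} if it consists of one horizontal cylinder of height $1$. Its \textit{diagram} $D$ records how the horizontal saddle connections $e_1,e_2,\dots$ are arranged on the two sides of the cylinder. There are finitely many diagrams. Up to $\Gamma$, the single-band surfaces with diagram $D$ are the points $(u,\alpha_D)$ with all $u(e_i)>0$, where $\alpha_D$ is the class of the core curve. The circumference is $\omega(u,\alpha_D)$. The remaining coordinate of $u$ is the twist, which matters only modulo the circumference.

Counting lattice points in this cone, we find $O(N^{d-1})$ such square-tiled surfaces with exactly $N$ squares. The number with at most $N$ squares is asymptotic to $p_DvN^d$, which defines $p_D$.

For $L\ge1$ let $\lambda_L=L^{-d}\sum_{w\in L^{-1}\Lambda}du\otimes\delta_w$. Let $\lambda_L^D$ be its restriction to those $x$ for which $Lx$ is single-band with diagram $D$. This measure is invariant under $\Gamma$ and $h_t$. By the description above,
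\begin{equation}\label{eq:mass}
\lambda_L^D\{\Area\le A\}=p_DvA^d=p_D\,\lambda\{\Area\le A\}.
\end{equation}

\begin{Lemma}\label{l:thin}
We have $\mu\{\sys<\eps\}\ll\eps^c$ and $\lambda_L^D\{1/2\le\Area\le2,\ \sys<\eps\}\ll\eps^c+L^{-1}$. The number of single-band square-tiled surfaces with $N$ squares and $\sys<\eps\sqrt N$ is $O\big((\eps^c+N^{-1/2})N^{d-1}\big)$.
\end{Lemma}

\begin{proof}
By Y.~Minsky and B.~Weiss~\cite[Theorem 6.3]{MW}, there is $\rho_0>0$ with the following property. Let $x\in M$ and $0<\rho\le\rho_0$, and suppose that every saddle connection of $h_tx$ reaches length $\rho$ for some $t$ in an interval $I$. Then $\sys(h_tx)<\eps$ on a proportion $O((\eps/\rho)^c)$ of $I$. Almost every $x$ satisfies the hypothesis for all long intervals $[0,T]$. Invariance of $\mu$ then gives the first bound.

For the second bound, discard the surfaces with a horizontal saddle connection shorter than $1$. The circumference is of order $L$, so they have mass $O(L^{-1})$. For the others let $I$ be a full period of the twist. Its length is of order $L^2$, and non-horizontal saddle connections have height at least $1/L$, so the hypothesis holds.

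The third bound is proved in the same way after rescaling by $L=\sqrt N$. Here the twists correspond to integer times $t$, and a time step of size at most $1$ changes lengths by a factor of at most $2$.
\end{proof}

\section{Monodromy and residue classes of core curves}\label{s:monodromy}

For $\gamma\in\Lambda$ put $T_\gamma y=y+\omega(y,\gamma)\gamma$. If $\gamma$ is the core of a cylinder on some surface in $\tQ$, then $T_\gamma\in\Gamma$, because shearing the cylinder through a full turn is a loop in $\cQ$.

Let $\bar\Gamma$ be the image of $\Gamma$ in $\Sp(\bar\Lambda)$, and let $G$ be its closure in $\Sp(\bar\Lambda\otimes\widehat\Z)$. Let $\xi_D$ be a random point of the orbit $G\alpha_D$, with the invariant probability distribution. Modulo any $q$ it is uniform on the $\Gamma$-orbit of $\alpha_D$. In an expression such as $\omega(\xi_{D'},\xi_D)$ the two points are taken independent, even if $D=D'$.

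\begin{Proposition}\label{p:monodromy}
Let $D$ and $D'$ be diagrams of single-band surfaces in $\cQ$.
\begin{enumerate}
\item[(a)] The group $\bar\Gamma$ has finite index in $\Sp(\bar\Lambda)$. In particular it has property (T).
\item[(b)] The $p$-adic components of $\xi_D$ are independent. For odd $p$ the component is uniform on the primitive vectors of $\bar\Lambda\otimes\Z_p$.
\item[(c)] The $2$-adic component of $\omega(\xi_{D'},\xi_D)$ has a locally constant density $\sigma_{D,D'}$ on $\Z_2$.
\end{enumerate}
\end{Proposition}

We prove (a) by producing unipotent elements from transvections, as S.~Singh and T.~N.~Venkataramana do in~\cite{SV}.

\begin{proof}
Write $\alpha=\alpha_D$. Let $\cB$ be the set of $\beta\in\Lambda$, with arbitrary twist coordinate, whose values on the $e_i$ are of one of two kinds:
\begin{itemize}
\item $1$ on one edge which appears on both sides of the cylinder, and $0$ elsewhere;
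\item $1$ on one edge which appears twice on the top and on one which appears twice on the bottom, and $0$ elsewhere.
\end{itemize}
The number $k_\beta=\omega(\beta,\alpha)$ equals $1$ or $2$ respectively. We have $\cB+\Z\alpha=\cB$. The only constraint on the values on the $e_i$ is that the two sides have equal sums, so $\cB$ generates $\Lambda$.

The point $(\beta,\alpha)$ is a degenerate surface: a torus made of one square, or a pillowcase made of two. The vertical curve through the centers of the squares is a closed regular geodesic of class $\pm\beta$, and it avoids the collapsed edges. It persists when these edges are given small positive lengths. Hence $T_\beta\in\Gamma$.

Put $J_\beta=(T_\alpha T_\beta)^3$ if $k_\beta=1$, and $J_\beta=T_\alpha T_\beta T_{\alpha+\beta}$ if $k_\beta=2$. Multiplying $2\times2$ matrices shows that $J_\beta$ is $-1$ on the plane $\langle\alpha,\beta\rangle$. It is $+1$ on the orthogonal complement. With $\tilde\beta=2\beta/k_\beta$, the product $J_\beta J_{\beta'}$ therefore fixes $\alpha$ and satisfies
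\begin{equation}\label{eq:heis}
J_\beta J_{\beta'}\,y\equiv y+\omega(y,\alpha)(\tilde\beta-\tilde\beta')\pmod{\alpha}.
\end{equation}
If $y=\sum n_\beta\beta$ is orthogonal to $\alpha$, then $2y=\sum n_\beta k_\beta\tilde\beta$ with $\sum n_\beta k_\beta=0$. So the differences $\tilde\beta-\tilde\beta'$ generate a group containing $2\alpha^\perp$.

(a) By~\eqref{eq:heis} and $T_\alpha\in\Gamma$, the group $\bar\Gamma$ contains a lattice in the unipotent radical of the stabilizer of the line $\R\alpha$. By conjugation the same holds for $\alpha'=T_\beta\alpha$, and $\omega(\alpha,\alpha')\ne0$. Complete $\alpha$ and a multiple of $\alpha'$ to a rational symplectic basis. Then $\bar\Gamma$ meets nontrivially the root groups of $\pm2\epsilon_1$ and $\pm\epsilon_1\pm\epsilon_j$. Taking commutators, it meets all root groups nontrivially. Since $r\ge4$, it has finite index by the theorem of J.~Tits~\cite{Tits}.

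(b) Fix an odd prime $p$. The group $G$ contains $T_\gamma^t$ for $\gamma\in\cB\cup\{\alpha\}$ and $t\in\Z_p\subset\widehat\Z$. These elements generate a closed subgroup $G_p$ which acts only on the $p$-adic component and contains the $p$-adic components of all $J_\beta$. It suffices to show that $G_p$ moves any primitive vector $y$ to $\alpha$.

Some $\omega(y,\beta)$ is a unit. Replacing $y$ by $T_\beta y$ if necessary, we may assume that $\omega(y,\alpha)$ is a unit. The elements~\eqref{eq:heis} and their $p$-adic powers then move $y$ into the plane $\langle\alpha,\beta\rangle$. On this plane $T_\alpha^t$ and $T_\beta^t$ generate $\SL_2(\Z_p)$, which is transitive on primitive vectors.

(c) By (a) and strong approximation, the $2$-adic orbit of $\alpha$ is open and compact. So the law of $\xi_D$ is invariant under translation by $2^k\bar\Lambda\otimes\Z_2$ for some $k$. As $\omega(\xi_{D'},\bar\Lambda\otimes\Z_2)\supset2\Z_2$, the law of $\omega(\xi_{D'},\xi_D)$ is invariant under translation by $2^{k+1}\Z_2$.
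\end{proof}

Let $c_q(k)=\sum_{(s,q)=1}e(sk/q)$ be the Ramanujan sum, and put $A_q=\mathbb E\,c_q\big(\omega(\xi_{D'},\xi_D)-N\big)$. By (b) this is multiplicative in $q$, and $\sum_kA_{p^k}$ is the $p$-adic density of $\omega(\xi_{D'},\xi_D)$ at $N$. For odd $p$ the density is that of one coordinate of a random primitive vector, namely
\begin{equation}\label{eq:euler}
\frac{1-\one_{p\mid N}\,p^{1-r}}{1-p^{-r}}.
\end{equation}
Thus $|A_p|\le p^{1-r}$ and $A_{p^k}=0$ for $k\ge2$. By (c), $A_{2^k}=0$ for large $k$. Consequently, uniformly in $N$,
\begin{equation}\label{eq:series}
\sum_{q\le Q}A_q=\sigma_{D,D'}(N)\,\fs_r(N)+O(Q^{-1}).
\end{equation}

\section{Equidistribution of single-band surfaces in residue classes}\label{s:equi}

Let $U=B\times B'$ be one of the boxes of Lemma~\ref{l:boxes} which meets $M$. For $w\in\Lambda\cap LB'$ put $b(w)=1$ if the surfaces $(u,w)$, $u\in LB$, are single-band with diagram $D$. Put $b(w)=0$ otherwise.

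\begin{Proposition}\label{p:equi}
For all $q\ge1$ and $L\ge1$, all $\phi\in C^1_c(B')$, and all functions $F$ on $\bar\Lambda/q\bar\Lambda$ with $|F|\le1$,
\[
\frac1{L^d}\sum_{w\in\Lambda}b(w)F(w)\phi(w/L)=p_D\,\mathbb EF(\xi_D)\int\phi\ +\ O\big(\eps^{-C}q^d\,\|\phi\|_{C^1}L^{-\kappa}\big).
\]
The exponent $\kappa>0$ and the implied constant do not depend on $q$.
\end{Proposition}

\begin{proof}
Let $\cO$ be the $\Gamma$-orbit of $\alpha_D$ in $\bar\Lambda/q\bar\Lambda$, with its uniform probability measure. Take a bump function $\phi_0$ on $B$ with integral $1$. On $\Gamma\backslash(\tQ\times\cO)$ define
\[
\Phi(x,\xi)=\sum_{\gamma\in\Gamma}(\phi_0\otimes\phi)(\gamma x)\,F(\gamma\xi).
\]
By Lemma~\ref{l:boxes}, $\Phi$ and its derivative in the norm $\|\cdot\|_x$ are bounded by $H=\eps^{-C}\|\phi\|_{C^1}$. Its support lies in $\{1/2\le\Area\le2\}$.

Lift $\lambda_L^D$ to this space by setting $\xi=Lw\bmod q$. The lift is $h_t$-invariant, and the sum to be evaluated is $\lambda_L^D(\Phi)$. Let $\bar\Phi$ be the function of the area obtained by averaging $\Phi$ over each level set of the area and over $\cO$. By~\eqref{eq:mass}, $\lambda_L^D(\bar\Phi)=p_D\lambda(\bar\Phi)$, which is the main term. By invariance, the error equals $\lambda_L^D(\Phi_T)$ for any $T\ge1$, where
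\[
\Phi_T=\frac1T\int_0^T\Phi\circ h_t\,dt-\bar\Phi.
\]
This function is bounded by $2H$, and its derivative is $O(HT^2)$. Corollary~\ref{c:gap}, applied on each level set, gives $\|\Phi_T\|_{L^2(\lambda)}\ll HT^{-c}$ uniformly in $q$.

Now split $\Phi_T$ using the cutoff $\Psi_\delta$. To the part $(1-\Psi_\delta)\Phi_T$ apply Lemma~\ref{l:thin}. On the other part use $\lambda_L^D\le\lambda_L$, and bound $|\Phi_T(x,\xi)|$ by its sum over $\xi\in\cO$. In each box, $\lambda_L$ is a Riemann sum for $\lambda$ of mesh $1/L$. Since $|\cO|\le q^d$, we obtain
\[
|\lambda_L^D(\Phi_T)|\ll H(\delta^c+L^{-1})+q^dH\big(T^{-c}+\delta^{-C}T^2L^{-1}\big).
\]
It remains to take $T=\delta^{-C}=L^{1/4}$. For bounded $L$ there is nothing to prove.
\end{proof}

Define $a(u)$, for $u\in\Lambda\cap LB$, in the same way from the surfaces rotated by $\pi/2$ and a diagram $D'$. Rotation preserves the norm $\|\cdot\|_x$ and the triangulation charts, so Proposition~\ref{p:equi} holds for $a$ as well.

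\section{Count of square-tiled surfaces with exactly $N$ squares}\label{s:count}

Keep $U$, $a$ and $b$ as above, with $L=\sqrt N$. Let $\psi$ be the function $\psi_j$ attached to $U$.

\begin{Proposition}\label{p:box}
For $\eps\ge N^{-c}$,
\[
\sum_{\omega(u,w)=N}a(u)b(w)\,\psi\Big(\frac uL,\frac wL\Big)
=p_Dp_{D'}\,\sigma_{D,D'}(N)\,\fs_r(N)\,N^{d-1}\int_M\psi\,d\mu+O(\eps^{-C}N^{d-1-\kappa}).
\]
\end{Proposition}

\begin{proof}
We write $\lesssim$ for inequalities which hold up to a factor $\eps^{-C}N^{o(1)}$. The sum is supported on $|u|,|w|\le X=\eps^{-C}L$, and we may assume $X\le N^{0.51}$. Put $Y=X^{1+1/(10d)}$ and $Q=N^\eta$, with $\eta>0$ small. By Lemma~\ref{l:delta} the sum equals $1+O(1/Y)$ times
\begin{equation}\label{eq:circle}
\sum_{q\le2Y}\Big(\int_\R\hat h(qYz)\,S_q(z)\,dz+\varepsilon_qS_q(0)\Big),
\end{equation}
where $\varepsilon_q\ll Y^{-2}$ and
\[
S_q(z)=\sum_{u,w}a(u)b(w)\,\psi\Big(\frac uL,\frac wL\Big)\,c_q\big(\omega(u,w)-N\big)\,e\big(z(\omega(u,w)-N)\big).
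\]

\textit{Minor arcs.} The range $|z|>1/(C_0qX)$ is negligible, because $\hat h$ decays rapidly and $Y/X$ is a power of $X$. In the remaining range we separate the variables in $\psi$ by Fourier inversion, at the cost $\|\hat\psi\|_1\lesssim1$. Lemma~\ref{l:bilinear}, together with $(Y/X)^{d/2}=X^{1/20}$, gives
\[
|S_q(z)|\lesssim N^d\sqrt{q\,(q,N)}\,\Big(X^{-2+1/20}+\frac1{q^2(1+N|z|)^2}\Big).
\]
We sum over $q$ using $\sum_{q\le x}(q,N)^{1/2}\le x\,\tau(N)$, where $\tau$ is the divisor function.

The first term in the bracket contributes $\lesssim N^dX^{-2+1/20}Y^{-1/2}\le N^{d-1}X^{-9/20}$ to~\eqref{eq:circle}. The second term contributes $\lesssim N^dY^{-2}\le N^{d-1}X^{-1/(5d)}$ to the sum of the $\varepsilon_qS_q(0)$. It contributes $\lesssim N^{d-1}Q^{-1/2}$ to the integrals over the region where $q>Q$ or $|z|>Q/N$.

\textit{Major arcs.} Let $q\le Q$ and $|z|\le Q/N$. Here $\hat h(qYz)=1+O(Q^2Y/N)$, and $Y\le N^{0.53}$. The function $\psi(x)\,e\big(Nz(\Area(x)-1)\big)$ has $C^1$-norm $\lesssim Q$. Apply Proposition~\ref{p:equi} in $w$ for each fixed $u$, with $F(w)=c_q(\omega(u,w)-N)/q$, and then apply it in $u$. This gives
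\[
S_q(z)=N^d\Big(p_Dp_{D'}A_q\,I(Nz)+O(\eps^{-C}Q^CN^{-c})\Big),\qquad
I(y)=\int\psi(x)\,e\big(y(\Area(x)-1)\big)\,d\lambda.
\]
We have $I(y)=\int f(A)\,e(y(A-1))\,dA$, where $f(A)=A^{d-1}\int_M\psi(\sqrt A\,x)\,d\mu$ has $C^2$-norm $\lesssim1$. By Fourier inversion,
\[
\int_{|z|\le Q/N}I(Nz)\,dz=\frac1N\Big(\int_M\psi\,d\mu+O(\eps^{-C}Q^{-1})\Big).
\]
Summing over $q\le Q$ by~\eqref{eq:series} produces the main term. The total error is $\lesssim N^{d-1}(Q^{-1/2}+Q^CN^{-c})$, which is admissible for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:strata}]
If there is no single-band surface, the count is zero. Otherwise, sum Proposition~\ref{p:box} over the boxes which meet $M$ and over all $D,D'$. The left side becomes the required count, with each surface $x$ weighted by $\Psi_\eps(x/\sqrt N)$. By Lemma~\ref{l:thin}, removing this weight costs $O((\eps^c+N^{-1/2})N^{d-1})$. By the same lemma, $\sum_j\int_M\psi_j\,d\mu=dv+O(\eps^c)$. Taking for $\eps$ a small negative power of $N$, we obtain the stated formula with
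\begin{equation}\label{eq:constants}
c_{\cQ}=vp^2,\qquad \sigma_{\cQ}=\sum_{D,D'}\frac{p_Dp_{D'}}{p^2}\,\sigma_{D,D'},\qquad p=\sum_Dp_D.
\end{equation}
Both $\sigma_{\cQ}$ and $\sigma_{\cQ}\fs_r$ have mean $1$, the latter by~\eqref{eq:series}. So the cumulative count is asymptotic to $c_{\cQ}N^d$.
\end{proof}

\begin{Remark}\label{r:weights}
Surfaces with nontrivial stabilizer in $\Gamma$ only affect the error term. Indeed, in each box they are fixed by one of at most $\eps^{-C}$ elements $\gamma\ne1$. For each $\gamma$, both $u$ and $w$ lie in a proper subspace of $E$, so $\omega(u,w)=N$ has $O(X^{2d-3})$ solutions.

An automorphism which acts trivially on $\Lambda$ persists on all nearby surfaces. In the Abelian case it acts trivially on homology, so it is the identity. In the principal stratum with $2g+n\ge5$ it fixes all sections of the very ample bundle of Lemma~\ref{l:braids}, so it is again the identity. In these cases the weights may be omitted.
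\end{Remark}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Reduction to the principal stratum}
By~\cite[Propositions 4.1 and 4.2]{DGZZ3}, filling meanders correspond to square-tiled surfaces with one horizontal and one vertical band. Crossings correspond to squares, and bigons to simple poles. Let $d$ be the dimension of the principal stratum, which is $\cQ(1^{4g-4+n},-1^n)$ in general and $\mathcal H(1^{2g-2})$ in the oriented setting.

\begin{Lemma}\label{l:negligible}
Among the couples (arc system; gluing) with $N$ arcs, and in particular among the meanders with $N$ crossings, only $O(N^{d-2})$ fail to be filling or lie outside the principal stratum.
\end{Lemma}

\begin{proof}
Cap a regular neighborhood of the curves by discs. This gives a single-band surface of genus $g'\le g$, in a stratum of some dimension $d'$, with $d'=2$ for the torus. By~\cite[Section 4]{DGZZ3}, the original pair is determined by this surface, by at most $2(g-g')$ marked vertices, and by a bounded amount of further data. So there are $O(N^{d'-1+2(g-g')})$ possibilities.

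In the quadratic case $d'\le6g'-6+2n$. In the Abelian case, which requires $n=0$ and hence $g\ge2$, we have $d'\le\max(4g'-3,2)$. In both settings $d'+2(g-g')\le d-1$, unless $g'=g$ and the stratum is the principal one.
\end{proof}

The principal stratum over Teichm\"uller space is the complement of a proper analytic subset in a connected complex manifold. Its fundamental group therefore maps onto the mapping class group, where in the quadratic case the poles are unlabeled punctures.

\begin{proof}[Proof of Theorem~\ref{th:oriented}]
Here $r=2g$ and $\bar\Gamma=\Sp_{2g}(\Z)$. Each $\alpha_D$ is primitive, so formula~\eqref{eq:euler} holds for $p=2$ as well. Apply Theorem~\ref{th:strata}, with $c_{\cQ}=C_g^+$, and Lemma~\ref{l:negligible}.
\end{proof}

\subsection{The factor at the prime $2$}
Let now $\cQ=\cQ(1^{4g-4+n},-1^n)$, so that $r=d$ and $\bar\Lambda=\Lambda$. Let $Z$ and $P$ be the sets of zeros and poles. Related monodromy computations modulo $2$ appear in the work of D.~Baraglia and L.~Schaposnik on Hitchin systems~\cite{BS}.

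Reduction modulo $2$ embeds $\Lambda/2\Lambda$ in $H_1(S\setminus\Sigma;\F_2)$. Write $[\xi]$ for the image of $\xi$ in $H_1(S;\F_2)$. Then $\omega(\xi,\xi')\equiv[\xi]\cdot[\xi']\pmod2$. Let $\Lambda_0$ consist of those $\xi$ whose reduction is the sum of small loops around the points of an even subset $A(\xi)\subset\Sigma$. This subset is defined up to complement. We claim that
\begin{equation}\label{eq:mod4}
\omega(\xi,\xi')\equiv2\,|A(\xi)\cap A(\xi')|\pmod4\qquad\text{for }\xi,\xi'\in\Lambda_0.
\end{equation}
Both sides are bilinear and vanish if $\xi\in2\Lambda$. Join the points of $\Sigma$ by a chain of arcs. The circles around these arcs generate $\Lambda_0/2\Lambda$. Circles around disjoint arcs do not meet. Circles around adjacent arcs cross twice, on either side of one singularity of odd order, so they have $\omega=\pm2$. This proves~\eqref{eq:mod4}.

All this extends to $\Lambda\otimes\Z_2$. A separating core lies in $\Lambda_0$. If one of its sides has genus $g_1$ and $n_1$ poles, then by Gauss--Bonnet that side has $4g_1-2+n_1$ zeros.

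\begin{Lemma}\label{l:braids}
Suppose that $2g+n\ge5$.
\begin{enumerate}
\item[(a)] The group $\pi_1(\cQ)$ maps onto $\Sp(H_1(S;\F_2))\times\operatorname{Sym}(Z)\times\operatorname{Sym}(P)$.
\item[(b)] Every two-element subset of $\Sigma$ is $A(\gamma)$ for some $\gamma\in\Lambda_0$ such that $T_\gamma$ is the monodromy of a loop fixing all singularities.
\item[(c)] Let $g\ge1$ and $0\ne y\in H_1(S;\F_2)$. Let $A''$ consist of one zero and one pole if $n\ge1$, and of four zeros if $n=0$. Then there are cylinder cores $\gamma,\gamma'$ with $[\gamma]=[\gamma']=y$, $\omega(\gamma,\gamma')=0$ and $A(\gamma+\gamma')=A''$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For any effective divisor $P$ of degree $n$, the bundle $2K+P$ has degree at least $2g+1$, so it is very ample. With the curve and the poles fixed, $Z$ is a hyperplane section. The monodromy of hyperplane sections is the full symmetric group~\cite[Chapter III, \S1]{ACGH}. Together with surjectivity onto the mapping class group this gives (a).

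By very ampleness there are small families in which two zeros, a zero and a pole, or two poles collide, while the other singularities stay simple and distinct. The local models are $(z^2-t)\,dz^2$, $(z-t)z^{-1}dz^2$ and $z^{-1}(z-t)^{-1}dz^2$. Let $t$ go around $0$, twice in the first case and once in the others. The monodromy is the Dehn twist in a circle $\gamma$ around the two points, which acts as $T_\gamma^{\pm1}$. Conjugating by (a) gives (b).

Take two disjoint non-separating curves which together cut off an annulus with one pole if $n\ge1$, and a subsurface of genus one if $n=0$. They are the horizontal cores of a surface in $\cQ$, since every stable graph contributes positively to the volume~\cite[Theorem 1.5]{DGZZ2}. By Gauss--Bonnet the subsurface contains one zero or four zeros respectively. Conjugating by (a) gives (c).
\end{proof}

\begin{Proposition}\label{p:two}
Suppose that $2g+n\ge5$.
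\begin{enumerate}
\item[(i)] If both cores are non-separating, then $\sigma_{D,D'}(N)$ is $1/(1-4^{-g})$ for odd $N$, and $2-1/(1-4^{-g})$ for even $N$.
\item[(ii)] If exactly one core separates, then $\sigma_{D,D'}(N)=2\cdot\one_{2\mid N}$.
\item[(iii)] If both cores separate, then $\sigma_{D,D'}(N)=2\big(1+(-1)^{N/2}B\big)\one_{2\mid N}$, where $B$ is the mean of $(-1)^{|A(\xi_D)\cap A(\xi_{D'})|}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix $\xi'=\xi_{D'}$ and condition $\xi=\xi_D$ on its class modulo $2\Lambda$. In each case we find a compact one-parameter subgroup of $G$ which preserves this class, and hence the conditional law. We use the identity
\[
\omega(T_\gamma^t\xi,\xi')=\omega(\xi,\xi')+t\,\omega(\xi,\gamma)\,\omega(\gamma,\xi').
\]

(i) By Lemma~\ref{l:braids}(a), there is $\gamma\in\Gamma\alpha_D$ with $\omega(\xi,\gamma)$ and $\omega(\gamma,\xi')$ both odd. The group $\{T_\gamma^t:t\in2\Z_2\}$ shows that $\omega(\xi,\xi')$ is uniform on a coset of $2\Z_2$. The class $[\xi]$ is uniform among the nonzero classes, so this coset is odd with probability $2^{2g-1}/(2^{2g}-1)$.

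(ii) By symmetry let $\xi$ be the separating one. Since $A(\xi)$ defines a nontrivial partition of $\Sigma$, some set $A''$ as in Lemma~\ref{l:braids}(c) meets it in an odd number of points. Choose $\gamma,\gamma'$ for this $A''$ and for a class $y$ with $y\cdot[\xi']=1$. The commuting transvections $T_\gamma^t$ and $T_{\gamma'}^t$ preserve $\xi$ modulo $2\Lambda$. Their product shifts $\omega(\xi,\xi')$ by $t$ times
\[
\omega(\xi,\gamma)\,\omega(\gamma,\xi')+\omega(\xi,\gamma')\,\omega(\gamma',\xi')\equiv\omega(\xi,\gamma+\gamma')\equiv2\pmod4,
\]
by~\eqref{eq:mod4}. So $\omega(\xi,\xi')$ is uniform on $2\Z_2$.

(iii) For any two nontrivial partitions of a set into two parts, some pair of points is separated by both. Take $\gamma$ from Lemma~\ref{l:braids}(b) for such a pair. By~\eqref{eq:mod4}, $\omega(\xi,\gamma)\equiv\omega(\gamma,\xi')\equiv2\pmod4$. The group $\{T_\gamma^t:t\in\Z_2\}$ shows that $\omega(\xi,\xi')$ is uniform on a coset of $4\Z_2$. This coset is given by~\eqref{eq:mod4}.
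\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let first $(g,n)\ne(0,4)$, so that $r=d\ge4$. We have $c_{\cQ}=2^{-d}C_{g,n}$. By Theorem~\ref{th:strata} and Lemma~\ref{l:negligible}, it remains to check that $\sigma_{\cQ}=\sigma_{g,n}$.

Suppose that $2g+n\ge5$. By Lemma~\ref{l:braids}(a), the set $A(\xi_D)$ is uniform among the subsets with the prescribed numbers of zeros and poles. So the number $B$ in Proposition~\ref{p:two}(iii) is the product of the two factors $K$ in the definition of $B_{g,n}$. Averaging with the weights~\eqref{eq:weights}, as in~\eqref{eq:constants}, gives~\eqref{eq:sigma}.

Suppose that $(g,n)$ is $(2,0)$ or $(1,2)$. Part (i) of Proposition~\ref{p:two} holds with the same proof. Every surface in $\cQ$ is a hyperelliptic double cover of a surface in $\cQ(1^2,-1^6)$ or $\cQ(1,-1^5)$ respectively. The cover is branched at all poles, except for one distinguished pole $p_0$ in the second case. Pullback identifies the spaces $\Lambda\otimes\mathbb Q$ and doubles $\omega$. It identifies the monodromy groups, provided that in the second case we use the loops fixing $p_0$.

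A separating core is the pullback of a core which cuts off three branch points. A non-separating core is half of the pullback of a core which encloses two branch points. Hence, in the situations (ii) and (iii), $\omega(\xi_{D'},\xi_D)$ is respectively once and twice the corresponding quantity on the sphere. The latter has the law of Proposition~\ref{p:two}(iii), whose proof uses only loops fixing all poles.

For $(2,0)$ we have $\pi_0=48/49$. In situation (ii) the bias on the sphere is $K_6(2,3)=-1/5$. In situation (iii) it is $K_6(3,3)K_2(1,1)=0$, so $\sigma_{D,D'}=4\cdot\one_{4\mid N}$. This gives~\eqref{eq:sigma} with
\[
B_{2,0}=-\frac25\cdot\frac{48}{49^2}+\frac1{49^2}=-\frac{13}{1715}.
\]

For $(1,2)$ we have $\pi_0=24/25$ and $B_{1,2}=1/625$. A separating core corresponds to a set $\{p_0,p_1\}$, where $p_1$ is uniform among the four branch points. In situation (ii) the bias is $K_4(2,1)=0$. In situation (iii) it is $\frac14-\frac34=-\frac12$, so $\sigma_{D,D'}=\big(4-2(-1)^{N/4}\big)\one_{4\mid N}$. This gives~\eqref{eq:sigma} with the stated extra term.

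For $(0,4)$ a meander is a band of $2k$ squares with both sides folded and a twist $t\in\Z/k\Z$. It has four automorphisms, and its vertical multicurve has $\gcd(t,k)$ components. So $m_{0,4}(2k)=\varphi(k)/4$. This equals the main term, since $C_{0,4}=3/(4\pi^2)$ and $B_{0,4}=-1/3$.

Finally, if $g\ge1$, the density in (i) is positive everywhere and $\pi_0>0$. If $g=0$, two pairs of poles can share either one or two points, so $|B_{0,n}|<1$. This proves the positivity statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:arcs}]
By Lemma~\ref{l:negligible} it is enough to count single-band surfaces in the principal stratum. The circumference maps $\Lambda$ onto $k\Z$, where $k=1$ for a non-separating core and $k=2$ for a separating one. Counting lattice points in a slice of the cone, we find $k\,\one_{k\mid N}\,d\,p_DvN^{d-1}+O(N^{d-2})$ surfaces with diagram $D$ and $N$ squares. The number $p$ in~\eqref{eq:constants} equals $P_{g,n}$ or $P_g^+$. Now divide the formulas of Theorems~\ref{th:main} and~\ref{th:oriented} by the sum over $D$.
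\end{proof}

\appendix

\section{Spectral gap for flat unitary bundles}\label{a:gap}

Let $(\rho,V)$ be a unitary representation of $\Gamma$. The group $\SL_2(\R)$ acts unitarily on the space $\mathcal H_\rho$ of maps $f\colon M\to V$ with $f(\gamma x)=\rho(\gamma)f(x)$ and $|f|\in L^2(\Gamma\backslash M)$.

\begin{Theorem}\label{th:gap}
If $\rho$ has no almost invariant vectors, then $\mathcal H_\rho$ has none either.
\end{Theorem}

We use two known facts.
\begin{enumerate}
\item[(I)] The functions of mean zero in $L^2(\Gamma\backslash M)$ contain no almost invariant vectors~\cite{AGY,AR}; see also~\cite{AG}.
\item[(II)] At $x=(u,w)$ write $T_xM=\cE^+\oplus\cE^0\oplus\cE^-$, where $\cE^+=\{(y,0):\omega(y,w)=0\}$, $\cE^-=\{(0,y):\omega(u,y)=0\}$, and $\cE^0$ is the direction of $g_t$. The Lyapunov exponents of $g_t$ with respect to $\mu$ are positive on $\cE^+$ and negative on $\cE^-$~\cite{Veech,Forni}.
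\end{enumerate}
Step~1 below is a vector-valued form of the defect measures of L.~Tartar and P.~G\'erard~\cite{Tartar,Gerard}. Step~2 is modeled on the proof of relative property (T) for $\SL_2(\Z)\ltimes\Z^2$, as in~\cite{Burger}. Step~3 is Hopf's argument.

\begin{proof}
Let $f_n\in\mathcal H_\rho$ be almost invariant, with $|f_n|^2$ of mean $1$. The functions $|f_n|$ are almost invariant too, so $|f_n|\to1$ in $L^2(\Gamma\backslash M)$ by (I). All limits in $n$ are taken along a fixed free ultrafilter.

\smallskip
\textit{Step 1: a measure recording oscillations.} Let $K\subset M$ be compact. For a bounded operator $T$ on $L^2(K)$ put
\[
\varphi(T)=\lim_n\langle(T\otimes1)f_n,f_n\rangle.
\]
This is a positive functional. On compact operators it has the form $\operatorname{tr}(R\,T)$, with $R$ of trace class. For any orthogonal projections $P_k$ of finite rank which increase to the identity, expanding the product gives
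\[
\varphi_s(T):=\lim_k\varphi\big((1-P_k)T(1-P_k)\big)=\varphi(T)-\operatorname{tr}(R\,T).
\]
So $\varphi_s$ does not depend on the $P_k$, vanishes on compact operators, and satisfies $0\le\varphi_s\le\varphi$. It is unchanged when $K$ is enlarged, as one sees by taking $P_k$ which commute with $\one_K$. Like $\varphi$, it is invariant under conjugation by $\Gamma\times\SL_2(\R)$.

Restrict $\varphi_s$ to classical pseudodifferential operators of order $0$ with compactly supported kernel. Operators of order $-1$ are compact, so the result depends only on the principal symbol. It is nonnegative on a symbol $a\ge0$, because $a+\delta\chi^2$ is the symbol of an operator $T^*T$ whenever $\delta>0$ and $\chi$ is a cutoff equal to $1$ on the support of $a$. Thus $\varphi_s$ is integration of the symbol against a Radon measure $\nu$ on the cosphere bundle $S^*M$, and $\nu$ is invariant under $\Gamma\times\SL_2(\R)$.

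For multiplication by $\chi\ge0$ we have $\varphi_s(\chi)\le\varphi(\chi)=\int\chi\,d\mu$. So the projection of $\nu$ to $M$ is at most $\mu$. In particular $\nu$ is finite modulo $\Gamma$.

\smallskip
\textit{Step 2: $\nu=0$.} Let $T^*M=\mathcal F^+\oplus\mathcal F^0\oplus\mathcal F^-$ be the splitting dual to (II). Over almost every point, the three components of a covector respectively decay, stay constant and grow under $g_t$. By Poincar\'e recurrence, $\nu$ is carried by $\mathcal F^+\cup\mathcal F^0\cup\mathcal F^-$.

Let $H\subset E$ be the $\omega$-orthogonal complement of $u$ and $w$. It is constant along $\SL_2(\R)$-orbits. We have $T_xM=\mathfrak{sl}_2\oplus(\R^2\otimes H)$, and $\SL_2(\R)$ acts through its adjoint and standard representations. Accordingly, $\mathcal F^0$ is a weight line in $\mathfrak{sl}_2^*$. Each $\mathcal F^\pm$ is the sum of a weight line in $\mathfrak{sl}_2^*$ and of $\ell\otimes H^*$, where $\ell$ is a weight line in $(\R^2)^*$.

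A small rotation moves every weight line off all weight lines. So it maps the set carrying $\nu$ to a disjoint subset of $S^*M$. Since $\nu$ is invariant under rotations, $\nu=0$.

It follows that $\varphi_s(\one_K)=0$ for every $K$, that is,
\begin{equation}\label{eq:compact}
\lim_k\lim_n\|(1-P_k)f_n\|_{L^2(K)}=0.
\end{equation}
Choose the ranges of the $P_k$ to consist of continuous functions. For fixed $k$ the maps $P_kf_n$ are then equicontinuous on $K$.

\smallskip
\textit{Step 3: the $f_n$ become locally constant.} Let $\varpi$ be a compactly supported measure on pairs $(x,y)$ in $M$, with both marginals $O(\mu)$, such that $y$ is joined to $x$ by a segment in the direction $\cE^-$. We claim that
\begin{equation}\label{eq:hopf}
\lim_n\int|f_n(x)-f_n(y)|\,d\varpi=0.
\end{equation}
By almost invariance we may replace $(x,y)$ by $(g_tx,g_ty)$ for any fixed $t$. Given $\delta>0$, choose a compact set $K_0$ such that the complement of its image in $\Gamma\backslash M$ has measure less than $\delta$. Let $K$ be a compact neighborhood of $K_0$. By~\eqref{eq:compact}, choose $k$ with $\lim_n\|(1-P_k)f_n\|_{L^1(K)}<\delta$.

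By (II), the following holds for large $t$ outside a set of $\varpi$-measure $O(\delta)$. Some $\gamma\in\Gamma$ sends $g_tx$ into $K_0$, and sends $g_ty$ to a point of $K$ so close to $\gamma g_tx$ that the values of each $P_kf_n$ at the two points differ by less than $\delta$. Modulo $\Gamma$, the laws of $g_tx$ and $g_ty$ are $O(\mu)$ uniformly in $t$. So the terms involving $(1-P_k)f_n$ contribute $O(\delta)$ in the limit. The exceptional set also contributes $O(\delta)$, because $|f_n|\to1$. This proves~\eqref{eq:hopf}.

The same holds for $\cE^+$ by reversing time, and for $\cE^0$ by almost invariance. Two nearby points $(u,w)$ and $(u',w')$ of $M$ are joined by the path
\[
(u,w)\to(u,w'/t)\to(u/t,w')\to(u',w'),\qquad t=\omega(u,w'),
\]
whose steps follow $\cE^-$, $\cE^0$ and $\cE^+$. If the endpoints are independent and uniform in a small ball $B$, then the intermediate points have bounded densities. Hence $\|f_n-v_n(B)\|_{L^1(B)}\to0$, where $v_n(B)$ is the mean of $f_n$ on $B$.

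Thus $|v_n(B)|\to1$. Since $M$ is connected, $|v_n(B)-v_n(\gamma B)|\to0$ for every $\gamma\in\Gamma$. But $v_n(\gamma B)=\rho(\gamma)v_n(B)$, so $\rho$ has almost invariant vectors. This is a contradiction.
\end{proof}

\begin{Corollary}\label{c:gap}
Suppose that $r\ge4$ and that $\cQ$ contains a single-band surface. There is $c>0$ such that, uniformly over all $q$, all $\Gamma$-orbits $\cO\subset\bar\Lambda/q\bar\Lambda$, and all $\Phi$ of mean zero on $\Gamma\backslash(M\times\cO)$,
\[
\Big\|\frac1T\int_0^T\Phi\circ h_t\,dt\Big\|_2\ll T^{-c}\big(\|\Phi\|_2+\|\partial_\theta\Phi\|_2\big).
\]
Here $\partial_\theta$ is the derivative along rotations.
\end{Corollary}

\begin{proof}
Let $\rho$ be the direct sum, over all $q$ and $\cO$, of the spaces of functions of mean zero on $\cO$. It factors through $\bar\Gamma$ and has no invariant vectors. By Proposition~\ref{p:monodromy}(a) it has no almost invariant vectors. All the functions $\Phi$ lie in the single representation $L^2_0(\Gamma\backslash M)\oplus\mathcal H_\rho$, which has no almost invariant vectors by (I) and Theorem~\ref{th:gap}. In such a representation of $\SL_2(\R)$ one has
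\[
|\langle g\Phi,\Phi\rangle|\ll\|g\|^{-c}\big(\|\Phi\|_2+\|\partial_\theta\Phi\|_2\big)^2,
\]
see~\cite{CHH,Ratner}. Apply this to $g=h_t$ and expand the square of the norm.
\end{proof}

\section{Two lemmas on exponential sums}\label{a:sums}

The first lemma is a form of the identity of~\cite{DFI}. We include the derivation in order to have an explicit kernel.

\begin{Lemma}\label{l:delta}
There is a Schwartz function $h$ with $\hat h(0)=1$ such that, for large $Y$ and all integers $|k|\le Y^2$,
\[
\theta_Y\one_{k=0}=\sum_{q\le2Y}c_q(k)\Big(\int_\R\hat h(qYz)\,e(kz)\,dz+\varepsilon_q\Big).
\]
Here $\theta_Y=1+O(1/Y)$ and $\varepsilon_q=O(Y^{-2})$ do not depend on $k$.
\end{Lemma}

\begin{proof}
Take $W\in C_c^\infty((1,2))$ with $\int W=1$, and put $\theta_Y=Y^{-1}\sum_lW(l/Y)$. Pairing complementary divisors gives
\[
Y\theta_Y\one_{k=0}=\sum_{l\mid k,\ l\ge1}\Big(W\Big(\frac lY\Big)-W\Big(\frac{|k|}{lY}\Big)\Big).
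\]
Insert $\one_{l\mid k}=l^{-1}\sum_{q\mid l}c_q(k)$ and write $l=qj$. The terms with $q>2Y$ vanish. Put $I=\int W(t)\,dt/t$ and $h(y)=I-\sum_{j\ge1}j^{-1}W(|y|/j)$. The Riemann sum $\sum_jj^{-1}W(qj/Y)$ equals $I+O(q/Y)$. So the coefficient of $c_q(k)$ in $\theta_Y\one_{k=0}$ is $(qY)^{-1}h(k/qY)+O(Y^{-2})$, with an error independent of $k$.

The function $h$ is constant on $[-1,1]$. For $y>0$, Poisson summation gives $h(y)=-\sum_{m\ne0}\hat V(my)$ with $V(t)=W(1/t)/t$. So $h$ is a Schwartz function. Finally,
\[
\int_0^Rh=RI-\int W(t)\lfloor R/t\rfloor\,dt=\int W(t)\{R/t\}\,dt\longrightarrow\frac12\qquad\text{as }R\to\infty,
\]
so $\hat h(0)=1$.
\end{proof}

\begin{Lemma}\label{l:bilinear}
Let $\Omega$ be an integer $d\times d$ matrix of rank $r\ge4$. Let $a,b$ be functions on $\Z^d$, bounded by $1$ and supported in the ball of radius $X\ge1$. There is $C_0=C_0(\Omega)$ such that for all $q\ge1$ and $|z|\le1/(C_0qX)$ the sum
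\[
S=\sum_{u,w}a(u)b(w)\,c_q(u\cdot\Omega w-N)\,e(z\,u\cdot\Omega w)
\]
satisfies
\[
|S|\ll_\Omega X^{2d}\Big(1+\frac qX\Big)^{d/2}\sqrt{q\,\tau(q)\,(q,N)}\,\Big(\frac1X+\frac1{q(1+X^2|z|)}\Big)^2.
\]
\end{Lemma}

\begin{proof}
Let $\phi\ge0$ be a Schwartz function which is at least $1$ on the unit ball, with $\hat\phi$ supported in $[-1/4,1/4]^d$. Put $X_1=X+q$. By Cauchy--Schwarz,
\[
|S|^2\ll X^d\sum_u\phi(u/X_1)\,\Big|\sum_{(s,q)=1}e(-sN/q)\sum_wb(w)\,e\big((s/q+z)\,u\cdot\Omega w\big)\Big|^2.
\]
Expand the square, with variables $s,s',w,w'$, and apply Poisson summation in $u$. For large $C_0$ the coordinates of $z\Omega(w-w')$ are at most $1/(4q)$. Also $X_1\ge q$. So the sum over $u$ vanishes unless $s\Omega w\equiv s'\Omega w'\pmod q$, and in that case it equals $X_1^d\,\hat\phi(-X_1z\Omega(w-w'))$.

Write $s'=ts$ and sum over $s$. This gives
\[
|S|^2\ll X^dX_1^d\sum_{t\bmod q}|c_q((t-1)N)|\cdot\#\big\{(w,w'):\ \Omega w\equiv t\Omega w'\ (\mathrm{mod}\ q),\ \ |z\Omega(w-w')|\ll1/X\big\},
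\]
where $|w|,|w'|\le X$. For fixed $t$ and $w'$, the vector $\Omega w$ lies in one residue class modulo $q$ and in a ball of radius $O(X/(1+X^2|z|))$ in a space of dimension $r$. Each value of $\Omega w$ is taken $O(X^{d-r})$ times. So the number of pairs is
\[
\ll X^{2d}\Big(\frac1X+\frac1{q(1+X^2|z|)}\Big)^r.
\]
Finally, $|c_q(k)|\le(q,k)$ gives $\sum_t|c_q((t-1)N)|\le(q,N)\,q\,\tau(q)$. Since $r\ge4$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} F.~Arana-Herrera, \textit{Effective count of square-tiled surfaces with prescribed real and imaginary foliations in connected components of strata}, arXiv:2207.04091.

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, \textit{Geometry of algebraic curves I}, Springer, 1985.

\bibitem{AG} A.~Avila, S.~Gou\"ezel, \textit{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. \textbf{178} (2013).

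\bibitem{AGY} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, \textit{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES \textbf{104} (2006).

\bibitem{AR} A.~Avila, M.~J.~Resende, \textit{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem{BS} D.~Baraglia, L.~Schaposnik, \textit{Monodromy of rank 2 twisted Hitchin systems and real character varieties}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem{BK} J.~Bourgain, A.~Kontorovich, \textit{On Zaremba's conjecture}, Ann. of Math. \textbf{180} (2014).

\bibitem{Burger} M.~Burger, \textit{Kazhdan constants for $\SL(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991).

\bibitem{CHH} M.~Cowling, U.~Haagerup, R.~Howe, \textit{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem{DGZZ1} V.~Delecroix, \'E.~Goujard, P.~Zograf, A.~Zorich, \textit{Enumeration of meanders and Masur--Veech volumes}, Forum Math. Pi \textbf{8} (2020).

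\bibitem{DGZZ2} V.~Delecroix, \'E.~Goujard, P.~Zograf, A.~Zorich, \textit{Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves}, Duke Math. J. \textbf{170} (2021).

\bibitem{DGZZ3} V.~Delecroix, \'E.~Goujard, P.~Zograf, A.~Zorich, \textit{Higher genus meanders and Masur--Veech volumes}, arXiv:2304.02567.

\bibitem{DFI} W.~Duke, J.~Friedlander, H.~Iwaniec, \textit{Bounds for automorphic $L$-functions}, Invent. Math. \textbf{112} (1993).

\bibitem{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \textit{Effective counting of simple closed geodesics on hyperbolic surfaces}, arXiv:1905.04435.

\bibitem{Forni} G.~Forni, \textit{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem{Gerard} P.~G\'erard, \textit{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991).

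\bibitem{LZ} S.~Lando, A.~Zvonkin, \textit{Plane and projective meanders}, Theoret. Comput. Sci. \textbf{117} (1993).

\bibitem{Magee} M.~Magee, \textit{On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials}, arXiv:1609.05500.

\bibitem{MR} M.~Magee, R.~R\"uhr, \textit{Counting saddle connections in a homology class modulo $q$}, with an appendix by R.~Guti\'errez-Romo, arXiv:1809.00579.

\bibitem{MS} H.~Masur, J.~Smillie, \textit{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. \textbf{134} (1991).

\bibitem{MW} Y.~Minsky, B.~Weiss, \textit{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. \textbf{552} (2002).

\bibitem{Ratner} M.~Ratner, \textit{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987).

\bibitem{SV} S.~Singh, T.~N.~Venkataramana, \textit{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. \textbf{163} (2014).

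\bibitem{Tartar} L.~Tartar, \textit{$H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

\bibitem{Tits} J.~Tits, \textit{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris \textbf{283} (1976).

\bibitem{Veech} W.~Veech, \textit{The Teichm\"uller geodesic flow}, Ann. of Math. \textbf{124} (1986).

\end{thebibliography}

\end{document}
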